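\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\leaves}{\operatorname{leaves}}

\title{Asymmetric Task Systems via Logarithmic Cost Balancing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic $O(n)$-competitive online algorithm for every task system with $n$ states, with no symmetry assumption on the transition costs. Borodin, Linial, and Saks \cite{BLS}, who introduced the model in 1987, obtained the ratio $2n-1$ for symmetric costs and $O(n^2)$ in general. Our bound is optimal up to an absolute constant for every task system, and in the worst case also for randomized algorithms. As in the shortest path algorithm of Orlin and V\'egh \cite{OV}, we use a node potential to balance the directed costs, after which arcs can be treated much like undirected edges. A recursion on a small set of landmark nodes, chosen to work for all potentials at once, then yields the linear bound.
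\end{abstract}

\section{Introduction}

Let $N$ be a set of $n$ \emph{states}, and let $c(u,v)$ be the cost of moving from $u$ to $v$. The pair $(N,c)$ is a \emph{task system} if $c(v,v)=0$, $c(u,v)>0$ for $u\ne v$, and $c$ satisfies the triangle inequality. The costs $c(u,v)$ and $c(v,u)$ may differ. A \emph{task} is a vector $T\in\R^N_{\ge0}$. Starting from a state $s_0$, an online algorithm receives tasks $T_1,\ldots,T_h$ one at a time. On seeing $T_i$ it chooses a state $s_i$, and pays the \emph{transition cost} $c(s_{i-1},s_i)$ and the \emph{processing cost} $T_i(s_i)$. The algorithm is \emph{$\rho$-competitive} if it always pays at most $\rho\cdot\OPT+\beta$, where $\OPT$ is the cost of the best sequence of states in hindsight and $\beta$ does not depend on the task sequence. We write $\rho(N,c)$ for the infimum of the ratios attained by deterministic algorithms.

This model is due to Borodin, Linial, and Saks \cite{BLS}. They proved that $\rho(N,c)=2n-1$ whenever $c$ is symmetric; such systems are called \emph{metrical}. For general task systems they proved $\rho(N,c)=O(n^2)$. This leaves open whether asymmetry can make the ratio superlinear. We are not aware of any later improvement of the quadratic bound.

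We close this gap by showing that every task system with $n\ge 2$ states satisfies
\[
n\le\rho(N,c)\le O(n)\,,
\]
with an absolute constant in the upper bound (Theorem~\ref{thm:main} and Lemma~\ref{lem:lower}). The upper bound is the new part. Its constant is large, but if $c$ is the shortest path distance of a directed graph with $m$ arcs, we also obtain $\rho(N,c)\le n+4m$.

\medskip

Our starting point is an idea of Orlin and V\'egh \cite{OV}. A \emph{potential} $\pi:N\to\R$ defines the \emph{reduced cost} $c^\pi(u,v):=c(u,v)+\pi(u)-\pi(v)$, which has the same shortest paths as $c$. They choose $\pi$ so that $c^\pi$ is \emph{$\xi$-min-balanced}: each arc $e$ lies on a directed cycle of arcs with reduced cost at most $\xi c^\pi(e)$. This is enough symmetry to run a shortest path algorithm designed for undirected graphs. The same freedom is available in a task system, since a potential changes the total cost of a sequence of moves by a bounded amount. We use it to reach a different kind of balance.

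\begin{definition}\label{def:log}
A strongly connected directed graph with positive arc costs $c$ is \emph{log-balanced} if the values $1/c(e)$ form a circulation.
\end{definition}

A potential that maximizes $\sum_e\ln c^\pi(e)$ makes the graph log-balanced. A log-balanced graph with $m$ arcs is $m$-min-balanced, as one sees by decomposing the circulation into at most $m$ cycles.

To see why this notion helps, let the \emph{clock} $w(v)$ be the processing cost that the algorithm has paid so far in state $v$. If the clocks always satisfy
\begin{equation}\label{eq:lip}
w(v)-w(u)\le c^\pi(u,v)\qquad\text{for all }u,v\in N,
\end{equation}
then each clock is at most $\OPT$ plus a constant. The total processing cost is then at most $n\cdot\OPT$ plus a constant, and the problem is to maintain \eqref{eq:lip} with little movement. In an undirected graph, one keeps the two ends of an edge $e$ in step by walking back and forth on it, about $1/c(e)$ times per unit of clock increase. In a directed graph, walking back may be very expensive. Log-balance says that the frequencies $1/c^\pi(e)$ can be realized by moving only forward, at a total cost of $m$ per unit of clock increase. Most of our work goes into replacing $m$, which can be $n(n-1)$, by $O(n)$.

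\subsection{Related work}

\subsubsection{Task systems}
The results of \cite{BLS} include an upper bound $(2n-1)\psi$. Here the \emph{cycle offset ratio} $\psi$ is the largest ratio between the cost of a cycle and the cost of its reversal. For the distances in a directed cycle, $\psi=n-1$. Algorithms based on random walks were developed by Coppersmith, Doyle, Raghavan, and Snir \cite{CDRS} and by Tetali \cite{Tetali}; their guarantees for asymmetric costs also depend on parameters of this type. Our algorithm is a \emph{traversal algorithm} in the sense of \cite{BLS}: it follows a fixed route, and leaves each state after paying a prescribed amount there. The passage between continuous and discrete time in Section~\ref{sec:describe} is also from that paper; see \cite{BE} for a textbook account.

For metrical task systems, randomization reduces the ratio to $O(\log^2n)$, as shown by Bubeck, Cohen, Lee, and Lee \cite{BCLL}. Bubeck, Coester, and Rabani \cite{BCR} proved that this is tight in the worst case. Without symmetry, a simple example gives a randomized lower bound of $\Omega(n)$ (Lemma~\ref{lem:lower}). Our theorem therefore also determines the worst-case randomized ratio of general task systems as $\Theta(n)$.

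\subsubsection{Balancing, landmarks, and rounding}
Exact min-balancing goes back to Schneider and Schneider \cite{SS}, in the equivalent form of max-balancing. From \cite{OV} we take the principle of balancing first and then arguing as in the undirected case, with constant-factor losses permitted. We do not use the algorithms of that paper. The potential behind Definition~\ref{def:log} is the analytic center \cite{Sonnevend} of the polyhedron $\{\pi:c^\pi\ge0\}$.

Connecting each node to its nearest landmark, and directly to the few nodes that are closer, is the scheme used in the distance oracles of Thorup and Zwick \cite{TZ} for undirected graphs. Our landmarks form an $\varepsilon$-net in the sense of Haussler and Welzl \cite{HW}. To bound their number, we use that an additively weighted Voronoi assignment is determined by the sizes of its cells; compare \cite{AHA,DS}. The repeated halving of circulations in Section~\ref{sec:timetable} is an instance of integer decomposition for totally unimodular systems \cite{BT}. The proof of Lemma~\ref{lem:order} follows Wilson's cycle popping argument \cite{Wilson}.

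\subsection{Overview}
Section~\ref{sec:prelim} defines length functions and plans. A plan is a circulation with some extra structure, which prescribes how often each move should be made. Section~\ref{sec:plan} constructs a plan of cost $O(n)$ that enforces \eqref{eq:lip}; this part involves no tasks. Section~\ref{sec:online} converts any such plan into an online algorithm, and gives the lower bounds. Section~\ref{sec:conclusions} lists the remaining questions.

\section{Notation and preliminaries}\label{sec:prelim}

We view a task system as a complete directed graph $(N,A)$, where $A$ consists of the ordered pairs of distinct states, and we also call the states \emph{nodes}. Let $c_{\max}=\max_{u,v}c(u,v)$. Each nonempty $S\subseteq N$ induces a task system $(S,c)$. A \emph{circulation} is a nonnegative vector on the arcs with equal inflow and outflow at every node. Cycles are always simple and directed.

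Apart from the Karush--Kuhn--Tucker conditions for linearly constrained problems, we use two standard facts.
\begin{enumerate}[(F1)]
\item For every circulation $y$ in a directed graph with arc costs, there is an integer circulation $y'$ with $\lfloor y\rfloor\le y'\le\lceil y\rceil$ whose cost is at most that of $y$. Every integer circulation is a sum of cycles \cite{AMO}.
\item For $1\le d\le n$, any $n$ hyperplanes divide $\R^d$ into at most $\sum_{i=0}^d\binom ni\le(\eu n/d)^d$ open regions \cite[Chapter 6]{Matousek}.
\end{enumerate}

\paragraph{Length functions}
Different parts of the construction will need different potentials. The next definition lets us combine them by addition. A \emph{length function of mass $\lambda\ge0$} is a nonnegative function on $N\times N$ of the form
\[
\ell(u,v)=\lambda c(u,v)+\pi(u)-\pi(v)\,.
\]
The length functions of mass $1$ are thus the nonnegative reduced costs. Every length function satisfies the triangle inequality and has $\ell(v,v)=0$. A nonnegative linear combination of length functions is a length function, and its mass is the same combination of the masses. For nonempty $S\subseteq N$, let $\ell(v,S)=\min_{s\in S}\ell(v,s)$ and $\ell(S,v)=\min_{s\in S}\ell(s,v)$.

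\begin{lemma}\label{lem:length}
Let $\emptyset\ne S\subseteq N$.
\begin{enumerate}[(i)]
\item If $\ell$ is a length function, then the following are length functions of the same mass:
\begin{align*}
\ell^+_S(u,v)&:=\ell(u,v)+\ell(v,S)-\ell(u,S)\,,\\
\ell^-_S(u,v)&:=\ell(u,v)+\ell(S,u)-\ell(S,v)\,.
\end{align*}
\item Every length function of $(S,c)$ extends to a length function of $(N,c)$ of the same mass.
\end{enumerate}
\end{lemma}
\begin{proof}
Both functions in (i) differ from $\ell$ by a potential, and they are nonnegative by the triangle inequality. For (ii), let the given function have mass $\lambda$ and potential $\pi\in\R^S$. Put $\hat\pi(v)=\min_{s\in S}(\pi(s)+\lambda c(s,v))$ for $v\in N$. Nonnegativity on $S$ gives $\hat\pi=\pi$ on $S$. The triangle inequality gives $\hat\pi(v)\le\hat\pi(u)+\lambda c(u,v)$ for all $u,v\in N$.
\end{proof}

\paragraph{Plans}
A \emph{star} is a nonempty set of arcs with a designated \emph{center} $z$, such that either all its arcs leave $z$ or all its arcs enter $z$. The other endpoints are its \emph{leaves}. A single arc can be regarded as a star centered at its tail. A \emph{star flow} $x$ assigns positive values to the arcs of a star, and zero to all other arcs. Its \emph{rate} is $|x|=\sum_e x(e)$, and $\leaves(x)$ is the set of leaves of its star.

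\begin{definition}\label{def:plan}
A \emph{plan} $X$ is a finite list of star flows whose sum is a circulation. Its \emph{cost} is $\sum_{x\in X}\sum_{e}c(e)x(e)$.
\begin{itemize}
\item A vector $w\in\R^N$ \emph{obeys} $X$ if, for every $x\in X$ with center $z$,
\begin{equation}\label{eq:obey}
\min_{u\in\leaves(x)}w(u)-\frac1{|x|}\ \le\ w(z)\ \le\ \max_{u\in\leaves(x)}w(u)+\frac1{|x|}\,.
\end{equation}
\item The plan \emph{enforces} a length function $\ell$ on $E\subseteq A$ if every $w$ obeying $X$ satisfies $w(v)-w(u)\le\ell(u,v)$ for all $(u,v)\in E$.
\item The plan is \emph{complete} if it enforces some length function of mass $1$ on all of $A$.
\end{itemize}
\end{definition}

Informally, a star flow $x$ asks that some arc of its star be used in every period of length $1/|x|$. Section~\ref{sec:online} shows how to meet all these requests so that the clocks satisfy \eqref{eq:obey}.

Plans can be combined in two ways. The concatenation of several plans is a plan. Its cost is the sum of their costs, and a vector obeys it exactly when it obeys each of them. Also, multiplying all star flows of $X$ by $\lambda>0$ gives a plan $\lambda X$ with $\lambda$ times the cost. If $w$ obeys $\lambda X$, then $\lambda w$ obeys $X$. Hence, if $X$ enforces a length function of mass $\lambda$ on $A$, then $\lambda X$ is complete.

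\section{Constructing a plan of linear cost}\label{sec:plan}

Fix the constants $J=10^7$ and $K=5\cdot10^9$; we have not tried to optimize them. Our goal is the following theorem. The construction is summarized in Algorithm~\ref{alg:plan} in Section~\ref{sec:recursion}.

\begin{theorem}\label{thm:plan}
Every task system with $n$ states has a complete plan of cost at most $Kn$.
\end{theorem}

Balancing alone gives a plan that pays one unit for each arc it handles (Section~\ref{sec:sparse}). To see how one can do better, suppose for a moment that $c$ is symmetric. Sample a small constant fraction $L$ of the nodes as landmarks, and recursively find a complete plan for $L$. Attach each node to its nearest landmark. If an arc is at least as long as the attachments of both its endpoints, then the detour through their landmarks is only a constant factor longer than the arc. The expected number of other arcs is $O(n)$, and these can be handled one by one. The constant-factor loss is affordable because $L$ is small.

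Two things go wrong for directed costs. First, the detour for an arc $(u,v)$ needs landmarks with short paths \emph{into} $u$ and \emph{out of} $v$. Sampling instead provides landmarks with short paths out of $u$ and into $v$. In Section~\ref{sec:extend} we observe that the difference between the two is a potential.

Second, distances must be measured in the reduced cost produced by the recursive call. This cost depends on $L$, so $L$ is no longer an independent sample. Section~\ref{sec:landmarks} finds one set $L$ that works for every reduced cost, apart from a small set $B$ of exceptional nodes. A second recursive call takes care of $B$.

\subsection{A simple variant for sparse graphs}\label{sec:sparse}

The next lemma extends log-balancing from arcs to stars. It also allows a previously chosen length function to be included.

\begin{lemma}\label{lem:balance}
Let $\ell_0$ be a length function of mass $\lambda$, and let $F_1,\ldots,F_q$ be stars. There are a length function $\ell\ge\ell_0$ of mass $\lambda+1$ and a plan of cost at most $q$ with the following property. For each $i$, the number $r_i=\min_{e\in F_i}\ell(e)$ is positive, and the plan contains a star flow of rate $1/r_i$ that has the same center as $F_i$ and is supported on $\{e\in F_i:\ell(e)=r_i\}$.
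\end{lemma}
\begin{proof}
Consider the following problem in the variables $\pi\in\R^N$ and $r\in\R^q_{>0}$:
\[
\begin{aligned}
\max\ &\sum_{i=1}^q\ln r_i\\
\text{subject to }\ &r_i\le\ell_0(e)+c^\pi(e)&&\text{for all $i$ and all $e\in F_i$},\\
&0\le c^\pi(e)&&\text{for all $e\in A$}.
\end{aligned}
\]
Adding a constant to $\pi$ changes nothing, and the potentials with $c^\pi\ge0$ that vanish at a fixed node form a compact set. On this set, the function $\prod_i\min_{e\in F_i}(\ell_0(e)+c^\pi(e))$ is continuous, and it is positive at $\pi=0$. Hence an optimal solution $(\pi,r)$ exists. Put $\ell=\ell_0+c^\pi$. Then $\ell\ge\ell_0$, and optimality gives $r_i=\min_{e\in F_i}\ell(e)$.

The constraints are linear, so there are nonnegative Karush--Kuhn--Tucker multipliers. Denote them by $x_i(e)$ for the first group of constraints and by $x_0(e)$ for the second. Stationarity in $r_i$ says that $\sum_{e\in F_i}x_i(e)=1/r_i$. Stationarity in $\pi$ says that $y=x_0+x_1+\dots+x_q$ is a circulation. By complementary slackness, $x_i(e)>0$ implies $\ell(e)=r_i$ for $i\ge1$, and $x_0(e)>0$ implies $c^\pi(e)=0$.

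Form a plan from $x_1,\ldots,x_q$, together with a single-arc star flow for each positive entry of $x_0$. A potential does not change the cost of a circulation, so the cost of the plan is
\[
\sum_{e\in A}c^\pi(e)y(e)=\sum_{i=1}^q\sum_{e\in F_i}c^\pi(e)x_i(e)\le\sum_{i=1}^q\sum_{e\in F_i}\ell(e)x_i(e)=q\,.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:sparse}
For every $E\subseteq A$, there is a plan of cost at most $|E|$ that enforces a length function of mass $1$ on $E$. If $c$ is the shortest path distance in the graph $(N,E)$ with arc costs $c$, then this plan is complete.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:balance} with $\ell_0=0$ and one star for each arc of $E$, obtaining $\ell=c^\pi$. For $(u,v)\in E$, condition \eqref{eq:obey} reads $|w(v)-w(u)|\le c^\pi(u,v)$. For the second statement, take any $u,v\in N$ and add these inequalities along a shortest $u$--$v$ path in $(N,E)$. The reduced costs on the path sum to $c^\pi(u,v)$.
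\end{proof}

\subsection{Extending a plan from a subset}\label{sec:extend}

We now attach every node to a subset $S$ for which a complete plan is already known.

\begin{lemma}\label{lem:extend}
Let $\emptyset\ne S\subseteq N$, and suppose that $(S,c)$ has a complete plan of cost $\kappa$. Then $(N,c)$ has a plan $X$ of cost at most $\kappa+2n$, a length function $\ell$ of mass $2$, and a length function $g$ of mass $8$, such that every $w$ obeying $X$ satisfies
\begin{equation}\label{eq:extend}
w(v)-w(u)\le g(u,v)+2\ell(u,S)+2\ell(S,v)-3\ell(u,v)\qquad\text{for all }u,v\in N.
\end{equation}
In particular, $X$ enforces $g$ on the arcs with at least one endpoint in $S$.
\end{lemma}
\begin{proof}
The given plan enforces a length function of mass $1$ on the arcs inside $S$. Extend it to a length function $\ell_0$ of $(N,c)$ by Lemma~\ref{lem:length}(ii). For each $z\in N\setminus S$, take two stars with center $z$: all arcs from $z$ to $S$, and all arcs from $S$ to $z$. Lemma~\ref{lem:balance} gives a length function $\ell\ge\ell_0$ of mass $2$ and a plan of cost at most $2n$. Let $X$ be the concatenation of this plan and the given one.

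Suppose that $w$ obeys $X$, and let $u,v\in N$. There are nodes $a,b\in S$ with
\begin{align*}
\ell(a,u)&=\ell(S,u)\,,& w(u)&\ge w(a)-\ell(S,u)\,,\\
\ell(v,b)&=\ell(v,S)\,,& w(v)&\le w(b)+\ell(v,S)\,.
\end{align*}
If $u\in S$, take $a=u$; otherwise use the left inequality of \eqref{eq:obey} for the star flow that the lemma provides from $S$ into $u$. Likewise, take $b=v$ if $v\in S$, and otherwise use the right inequality for the star flow from $v$ to $S$. Since $a,b\in S$,
\[
w(b)-w(a)\le\ell_0(a,b)\le\ell(a,b)\le\ell(S,u)+\ell(u,v)+\ell(v,S)\,.
\]
Together, these inequalities give
\[
w(v)-w(u)\le\ell(u,v)+2\ell(S,u)+2\ell(v,S)\,.
\]
Let $g=2\ell^+_S+2\ell^-_S$, which is a length function of mass $8$ by Lemma~\ref{lem:length}(i). Substituting the definitions of $\ell^+_S$ and $\ell^-_S$ shows that the last bound equals the right-hand side of \eqref{eq:extend}.

Finally, if $u\in S$ or $v\in S$, then one of $\ell(u,S)$ and $\ell(S,v)$ is zero and the other is at most $\ell(u,v)$. The right-hand side of \eqref{eq:extend} is then at most $g(u,v)$.
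\end{proof}

\subsection{The recursive construction}\label{sec:recursion}

To use \eqref{eq:extend} on the other arcs, we need to bound the terms $\ell(u,S)$ and $\ell(S,v)$. The next lemma, proved in Section~\ref{sec:landmarks}, does so for a suitable set. Note that the set $L$ is chosen before the length function $\ell$.

\begin{lemma}\label{lem:landmarks}
If $n\ge J$, there is a nonempty set $L\subseteq N$ with $|L|\le n/200$ and the following property. For every length function $\ell$ of positive mass, there are
\begin{itemize}
\item length functions $\ell'$ and $\ell''$ of the same mass as $\ell$,
\item a node set $B$ with $1\le|B|\le n/100$, and
\item an arc set $E$ with $|E|\le8Jn$,
\end{itemize}
such that every arc $(u,v)\in A\setminus E$ with $u,v\notin B$ satisfies
\begin{equation}\label{eq:landmarks}
\ell(u,L)\le\ell(u,v)+\ell'(u,v)\qquad\text{and}\qquad\ell(L,v)\le\ell(u,v)+\ell''(u,v)\,.
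\end{equation}
\end{lemma}

\begin{algorithm}[htb]
\caption{\textsc{Build-Plan}}\label{alg:plan}
\begin{algorithmic}[1]
\Require A task system $(N,c)$ with $n$ states.
\Ensure A complete plan of cost at most $Kn$.
\If{$n<J$} \Return the plan of Corollary~\ref{cor:sparse} for the arc set $A$
\EndIf
\State choose $L$ as in Lemma~\ref{lem:landmarks}
\State extend \Call{Build-Plan}{$L,c$} by Lemma~\ref{lem:extend}, obtaining $X_1$, $\ell$, and $g_1$
\State obtain $\ell'$, $\ell''$, $B$, and $E$ from Lemma~\ref{lem:landmarks} for this $\ell$
\State extend \Call{Build-Plan}{$B,c$} by Lemma~\ref{lem:extend}, obtaining $X_2$ and a function $g_2$ of mass $8$
\State apply Corollary~\ref{cor:sparse} to $E$, obtaining $X_3$ and a function $g_3$ of mass $1$
\State $X\gets$ the concatenation of $X_1$, $X_2$, and $X_3$
\State \Return $27X$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:plan}]
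We show by induction on $n$ that Algorithm~\ref{alg:plan} is correct. For $n<J$, it returns a complete plan of cost at most $n(n-1)\le Kn$; this plan is empty when $n=1$. For $n\ge J$, both recursive calls are made on smaller task systems. Every arc falls into at least one of three cases.

\paragraph{Case I: the arc has an endpoint in $B$.} By Lemma~\ref{lem:extend}, $X_2$ enforces $g_2$ on it.

\paragraph{Case II: the arc belongs to $E$.} By Corollary~\ref{cor:sparse}, $X_3$ enforces $g_3$ on it.

\paragraph{Case III: the arc is $(u,v)\notin E$, with $u,v\notin B$.} Let $w$ obey $X_1$. Substituting \eqref{eq:landmarks} into \eqref{eq:extend} for $S=L$ gives
\[
w(v)-w(u)\le g_1(u,v)+\ell(u,v)+2\ell'(u,v)+2\ell''(u,v)\,.
\]

All length functions are nonnegative. Therefore $X$ enforces the sum
\[
g_1+\ell+2\ell'+2\ell''+g_2+g_3
\]
on all of $A$. This sum has mass $8+2+4+4+8+1=27$, so $27X$ is complete. By the induction hypothesis, its cost is at most
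\begin{align*}
27\bigl((K|L|+2n)+(K|B|+2n)+|E|\bigr)
&\le27\left(\frac{3K}{200}+4+8J\right)n\\
&=(0.405K+108+216J)\,n\ \le\ Kn\,.\qedhere
\end{align*}
\end{proof}

\subsection{Landmarks for all potentials}\label{sec:landmarks}

It remains to prove Lemma~\ref{lem:landmarks}. A potential has $n$ parameters, which is too many for a union bound over a sample of $n/200$ nodes. We will replace it by a potential that depends on its values at only $k\le n/J$ nodes. The sets that the landmarks must meet then have the following form.

\begin{definition}
A \emph{$k$-lens} is a set
\begin{equation}\label{eq:lens}
\Bigl\{v\in N:\ \min_{p\in P}\bigl(\alpha_p+c(p,v)\bigr)+\min_{q\in Q}\bigl(c(v,q)+\beta_q\bigr)<0\Bigr\}\,,
\end{equation}
where $P,Q\subseteq N$ are nonempty sets of at most $k$ nodes each, $\alpha\in\R^P$, and $\beta\in\R^Q$.
\end{definition}

The \emph{reversed} task system, with costs $\bar c(u,v)=c(v,u)$, has the same $k$-lenses: exchange $(P,\alpha)$ with $(Q,\beta)$. In the next bound, it is important that the base is proportional to $n/k$ and not to $n$.

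\begin{lemma}\label{lem:count}
For $1\le k\le n/2$, there are at most $(\eu n/k)^{6k}$ distinct $k$-lenses.
\end{lemma}
\begin{proof}
We first normalize the representation of a lens. By adding nodes with large weights, we may assume $|P|=|Q|=k$. Next, increase all weights by small generic positive amounts. Negative values of the sum in \eqref{eq:lens} remain negative, and the other values become positive, so the lens is unchanged. For each $v$, the two minima are now attained at unique nodes $p(v)\in P$ and $q(v)\in Q$.

Fix $P$. We claim that the map $v\mapsto p(v)$ is determined by the numbers of nodes sent to the elements of $P$. Suppose that weights $\alpha$ and $\alpha'$ give different maps $p$ and $p'$ with the same numbers. Since the minimizers for $\alpha$ are unique,
\[
\sum_{v\in N}\bigl(\alpha_{p(v)}+c(p(v),v)\bigr)<\sum_{v\in N}\bigl(\alpha_{p'(v)}+c(p'(v),v)\bigr)\,.
\]
The $\alpha$-terms cancel, leaving $\sum_vc(p(v),v)<\sum_vc(p'(v),v)$. The same argument for $\alpha'$ gives the opposite inequality, a contradiction. Hence there are at most $\binom{n+k-1}{k-1}\le(2\eu n/k)^k$ possible maps $p$. The same bound holds for $q$ when $Q$ is fixed.

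Given $P$, $Q$, and both maps, the lens is determined by the signs of the $n$ affine functions
\[
(\alpha,\beta)\mapsto\alpha_{p(v)}+c(p(v),v)+c(v,q(v))+\beta_{q(v)}\qquad(v\in N)
\]
at a point of $\R^{2k}$ where none of them vanishes. By (F2), there are at most $(\eu n/(2k))^{2k}$ such sign vectors. There are $\binom nk\le(\eu n/k)^k$ choices for each of $P$ and $Q$. The number of lenses is thus at most
\[
\left(\frac{\eu n}{k}\right)^{2k}\left(\frac{2\eu n}{k}\right)^{2k}\left(\frac{\eu n}{2k}\right)^{2k}=\left(\frac{\eu n}{k}\right)^{6k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:landmarks}]
Let $k=\lfloor n/J\rfloor$, so that $k\ge1$ and $J\le n/k\le2J$.

\paragraph{Choosing the landmarks.}
Draw $s=\lceil1200k\ln(\eu n/k)\rceil$ nodes uniformly and independently. A fixed set of more than $n/200$ nodes is missed with probability less than $\eu^{-s/200}\le(\eu n/k)^{-6k}$. By Lemma~\ref{lem:count} and the union bound, some outcome $L$ has the property that
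\begin{equation}\label{eq:net}
\text{every $k$-lens disjoint from $L$ has at most $n/200$ nodes.}
\end{equation}
Since $\ln(2\eu J)<18$, we have $1\le|L|\le s\le21600k\le n/200$.

\paragraph{Simplifying the potential.}
Now let $\ell(u,v)=\lambda c(u,v)+\pi(u)-\pi(v)$ be any length function with $\lambda>0$. Let $Q$ be a uniformly random set of $k$ nodes. For a fixed $u$, sort the nodes by $\ell(u,\cdot)$, breaking ties in a fixed way. The expected number of nodes preceding the first element of $Q$ is $(n-k)/(k+1)\le n/k$. We can therefore fix $Q$ so that
\[
E_1:=\{(u,v)\in A:\ \ell(u,v)<\ell(u,Q)\}
\]
has at most $n^2/k$ arcs. Put $\ell'=\ell^+_Q$, which has mass $\lambda$ by Lemma~\ref{lem:length}(i). For $u\in N$, define
\[
R(u):=\{v\in N:\ \ell'(u,v)<\ell'(u,L)\}\,.
\]
Each set $R(u)$ is disjoint from $L$.

\paragraph{The exceptional nodes.}
Start with $P=\emptyset$, and write $B'=\bigcup_{p\in P}R(p)$. As long as some node $u$ has $|R(u)\setminus B'|>n/k$, add $u$ to $P$. Each step adds more than $n/k$ nodes to $B'$, so the process ends with $|P|<k$. At that point,
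\[
E_2:=\{(u,v)\in A:\ v\in R(u)\setminus B'\}
\]
has at most $n^2/k$ arcs.

We claim that $|B'|\le n/200$. This is clear if $P=\emptyset$. Otherwise, by the definition of $\ell'$, a node $v$ belongs to $B'$ exactly when
\[
\min_{p\in P}\bigl(\ell(p,v)-\ell(p,Q)-\ell'(p,L)\bigr)+\min_{q\in Q}\ell(v,q)<0\,.
\]
The term $-\pi(v)$ in the first minimum cancels the term $\pi(v)$ in the second. After division by $\lambda$, the condition becomes that of \eqref{eq:lens}, with
\[
\alpha_p=\frac{\pi(p)-\ell(p,Q)-\ell'(p,L)}{\lambda}\,,\qquad\beta_q=-\frac{\pi(q)}{\lambda}\,.
\]
Thus $B'$ is a $k$-lens disjoint from $L$, and \eqref{eq:net} proves the claim.

\paragraph{The remaining arcs.}
Let $(u,v)\in A\setminus(E_1\cup E_2)$ with $v\notin B'$. Then $\ell(u,Q)\le\ell(u,v)$. Also $v\notin R(u)$, so some $b\in L$ has $\ell'(u,b)\le\ell'(u,v)$. It follows that
\[
\ell(u,L)\le\ell(u,b)=\ell'(u,b)-\ell(b,Q)+\ell(u,Q)\le\ell'(u,v)+\ell(u,v)\,.
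\]
This is the first inequality of \eqref{eq:landmarks}.

For the second, note that \eqref{eq:net} also holds in the reversed task system, and that $(u,v)\mapsto\ell(v,u)$ is a length function of mass $\lambda$ there. Apply the argument to it and reverse the result. We obtain a length function $\ell''$ of mass $\lambda$, a set $B''$ of at most $n/200$ nodes, and a set $E_3$ of at most $2n^2/k$ arcs, such that $\ell(L,v)\le\ell(u,v)+\ell''(u,v)$ whenever $(u,v)\in A\setminus E_3$ and $u\notin B''$.

Set $E=E_1\cup E_2\cup E_3$, so that $|E|\le4n^2/k\le8Jn$. Set $B=B'\cup B''$, adding an arbitrary node if this set is empty.
\end{proof}

\section{The online algorithm}\label{sec:online}

Throughout this section, $n\ge2$, and $X$ is a complete plan of cost $\kappa$ that enforces $c^\pi\ge0$ on $A$. The plan is nonempty, since every vector obeys the empty plan. We first round $X$ to a sequence of cycles, each with a scheduled time. The algorithm then interleaves these cycles into a single walk, reading the time at each node from that node's own clock.

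\subsection{From a plan to a timetable}\label{sec:timetable}

\begin{lemma}\label{lem:timetable}
There are cycles $C_1,C_2,\ldots$, times $0<t_1<t_2<\cdots$ tending to infinity, and a number $M>0$ with the following properties.
\begin{enumerate}[(i)]
\item Each cycle in the sequence occurs infinitely often.
\item For every $t\ge0$, we have $\sum_{j:\,t_j\le t}c(C_j)\le4\kappa(t+M)$.
\item For every $x\in X$ and $t\ge0$, there is an index $j$ with $t<t_j<t+1/|x|$ such that $C_j$ contains the center and a leaf of $x$.
\end{enumerate}
\end{lemma}

We call such a sequence a \emph{timetable}.

\begin{proof}
Build an auxiliary network on $N$, with an additional node $z_x$ for each $x\in X$. Let $z$ be the center of $x$. If the arcs of $x$ leave $z$, add a \emph{stem} $(z,z_x)$ with cost $0$ and flow $4|x|$. For each leaf $u$, add an arc $(z_x,u)$ with cost $c(z,u)$ and flow $4x(z,u)$. If the arcs of $x$ enter $z$, use the stem $(z_x,z)$ and the arcs $(u,z_x)$ in the same way. These flows form a circulation $y$ of cost $4\kappa$.

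Choose integer powers of two $\delta\le M$ such that $\delta\le1/(4|x|)\le M$ for all $x\in X$. Bisect $[0,M]$ repeatedly, down to intervals of length $\delta$. To each interval $I$ that arises, we assign an integer circulation $y_I$ of the auxiliary network such that
\begin{equation}\label{eq:dyadic}
y_I\ge\bigl\lfloor|I|\,y\bigr\rfloor\,.
\end{equation}
For $I=[0,M]$, round $My$ by (F1); the result costs at most $4\kappa M$. If $I$ has halves $I'$ and $I''$, obtain $y_{I'}$ by rounding $y_I/2$, and put $y_{I''}=y_I-y_{I'}$. Both are at least $\lfloor y_I/2\rfloor$. Since $\lfloor\lfloor a\rfloor/2\rfloor=\lfloor a/2\rfloor$ for real $a$, condition \eqref{eq:dyadic} is preserved.

For each interval $I$ of length $\delta$, contract the stems. This turns $y_I$ into an integer circulation of $(N,A)$ with the same cost. Decompose it into cycles, and give these distinct times in the interior of $I$. Repeat the resulting schedule with period $M$. Each period costs at most $4\kappa M$, so (i) and (ii) hold.

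For (iii), let $\Delta$ be the smallest integer power of two that is at least $1/(4|x|)$. Then $\delta\le\Delta\le M$ and $2\Delta<1/|x|$. The interval $[t,t+2\Delta]$ contains an interval $[i\Delta,(i+1)\Delta]$ with $i$ a nonnegative integer. Modulo $M$, this is one of our intervals $I$. By \eqref{eq:dyadic}, $y_I$ is positive on the stem of $x$, and hence on an arc between $z_x$ and a leaf. Now $y_I$ is the sum of the circulations of its subintervals of length $\delta$. Thus some cycle scheduled in the interior of $[i\Delta,(i+1)\Delta]$ contains an arc of the star of $x$.
\end{proof}

\subsection{Description of the algorithm}\label{sec:describe}

The algorithm simulates a \emph{walker} that may change state in the middle of a task. If the walker spends a fraction $\theta$ of task $T$ at node $v$, it pays $\theta T(v)$, and the clock $w(v)$ increases by this amount. All clocks start at zero, and the walker starts at a node of $C_1$.

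Each node $v$ that occurs in the timetable has a pointer $j(v)$, initially the index of the first cycle through $v$. The walker stays at $v$ until $w(v)=t_{j(v)}$. It then leaves along the arc of $C_{j(v)}$, and we call $j(v)$ the \emph{label} of this move. The pointer then advances to the next cycle through $v$, which exists by Lemma~\ref{lem:timetable}(i).

When a task arrives, the algorithm simulates the walker for the whole task. It then processes the task in the cheapest state that the walker visited during it. Algorithm~\ref{alg:online} gives the details.

\begin{algorithm}[htb]
\caption{\textsc{Follow-Timetable}}\label{alg:online}
\begin{algorithmic}[1]
\Require A timetable $(C_j,t_j)_{j\ge1}$, and tasks $T_1,T_2,\ldots$ arriving online.
\Ensure States $s_1,s_2,\ldots$
\State $w\gets0$; \ $z\gets$ a node of $C_1$
\State for each node $v$ in the timetable, set $j(v)\gets\min\{j:v\in C_j\}$
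\For{$i=1,2,\ldots$}
  \State $\theta\gets1$; \ $W\gets\{z\}$ \Comment{$\theta$ is the remaining fraction of $T_i$}
  \While{$w(z)+\theta T_i(z)\ge t_{j(z)}$}
    \State $\theta\gets\theta-(t_{j(z)}-w(z))/T_i(z)$; \ $w(z)\gets t_{j(z)}$
    \State $z'\gets$ the successor of $z$ on $C_{j(z)}$
    \State $j(z)\gets\min\{j>j(z):z\in C_j\}$
    \State $z\gets z'$; \ $W\gets W\cup\{z\}$
  \EndWhile
  \State $w(z)\gets w(z)+\theta T_i(z)$
  \State process $T_i$ in a state $s_i\in W$ that minimizes $T_i(s_i)$
\EndFor
\end{algorithmic}
\end{algorithm}

Whenever the condition of the while loop is tested, we have $w(z)<t_{j(z)}$. Hence $T_i(z)>0$ inside the loop. The loop terminates because the clocks are bounded during a task, and only finitely many times $t_j$ lie below any bound.

\subsection{Analysis}\label{sec:analysis}

\begin{theorem}\label{thm:main}
Algorithm~\ref{alg:online} is $(n+4\kappa)$-competitive. Consequently, every task system with $n$ states has a deterministic $(4K+1)n$-competitive algorithm. If $c$ is the shortest path distance of a strongly connected directed graph with $m$ arcs, there is also a deterministic $(n+4m)$-competitive algorithm.
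\end{theorem}

The main step is to show that the clocks obey the plan. The walker need not traverse the cycles in the order of the timetable. However, a node cannot get ahead of a cycle until all other nodes of the cycle have caught up.

\begin{lemma}\label{lem:order}
At no moment does a cycle $C_j$ contain nodes $u$ and $v$ with $w(u)<t_j<w(v)$.
\end{lemma}
\begin{proof}
We mark some indices as \emph{retired}; initially there are none. For a node $u$ in the timetable, let $f(u)$ be the smallest unretired index of a cycle through $u$. We maintain the following invariant. The moves made so far, with their labels, consist of
\begin{enumerate}[(a)]
\item all arcs of $C_j$, with label $j$, for each retired $j$; and
\item the arcs of a simple path $P$ from the walker's starting node to its current node, where the arc leaving $u$ has label $f(u)$.
\end{enumerate}

Suppose that the invariant holds and the walker is at $v$. No arc of $P$ leaves $v$, so the labels of the earlier moves out of $v$ are exactly the retired indices of cycles through $v$. The next move therefore has label $f(v)$. Append it to $P$. If $P$ remains a simple path, the invariant is preserved.

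Otherwise, the move closes a cycle $Z$ at the end of $P$. For each arc $(u,u')$ of $Z$, the index $f(u)$ is unretired and $C_{f(u)}$ passes through $u'$. Hence $f(u')\le f(u)$. Going around $Z$, we see that all its labels equal a single index $j$. Thus all arcs of $Z$ belong to $C_j$, and so $Z=C_j$. Retire $j$ and delete the arcs of $Z$ from $P$. The tails of the remaining arcs of $P$ are not on $Z$, so their values of $f$ do not change. The invariant holds again.

Now let $v\in C_j$ and $w(v)>t_j$. The clock of $v$ can pass $t_j$ only while the walker is at $v$, and only after the move with label $j$ out of $v$ has been made. As shown above, $j$ is retired at such a moment. Each node $u$ of $C_j$ has then made its move with label $j$, which implies $w(u)\ge t_j$.
\end{proof}

\begin{lemma}\label{lem:obey}
The clock vector $w$ obeys $X$ at all times. In particular, it always satisfies \eqref{eq:lip}.
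\end{lemma}
\begin{proof}
Let $x\in X$ have center $z$. By Lemma~\ref{lem:timetable}(iii), some cycle $C_j$ with $w(z)<t_j<w(z)+1/|x|$ contains $z$ and a leaf $u$. Lemma~\ref{lem:order} gives $w(u)\le t_j<w(z)+1/|x|$. This proves the left inequality of \eqref{eq:obey}.

The right inequality is immediate if $w(z)\le1/|x|$, since $w\ge0$. Otherwise, some cycle $C_j$ with $w(z)-1/|x|<t_j<w(z)$ contains $z$ and a leaf $u$. Lemma~\ref{lem:order} gives $w(u)\ge t_j>w(z)-1/|x|$, as required. Finally, \eqref{eq:lip} holds because $X$ enforces $c^\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider tasks $T_1,\ldots,T_h$. Let $w_i$ be the clock vector after $T_i$, with $w_0=0$. Let $s_0=o_0,o_1,\ldots,o_h$ be an optimal sequence of states. During $T_i$, the clock of a node $v$ increases by at most $T_i(v)$. Together with Lemma~\ref{lem:obey}, this gives
\[
w_i(o_i)\le w_{i-1}(o_i)+T_i(o_i)\le w_{i-1}(o_{i-1})+c^\pi(o_{i-1},o_i)+T_i(o_i)\,.
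\]
Summing over $i$ yields $w_h(o_h)\le\OPT+\pi(o_0)-\pi(o_h)$. Since $c^\pi\ge0$, any two values of $\pi$ differ by at most $c_{\max}$. Hence, for every $v\in N$,
\[
w_h(v)\le w_h(o_h)+c^\pi(o_h,v)\le\OPT+c(o_h,v)+\pi(o_0)-\pi(v)\le\OPT+2c_{\max}\,.
\]

The walker's processing cost is $\sum_vw_h(v)\le n(\OPT+2c_{\max})$. Every move with label $j$ uses a different arc of $C_j$, and is made when some clock equals $t_j$. By Lemma~\ref{lem:timetable}(ii), the walker's transition cost is therefore at most $4\kappa(\OPT+2c_{\max}+M)$.

It remains to compare the algorithm with the walker. For task $T_i$, the walker pays a weighted average of the values $T_i(v)$, $v\in W$, and the algorithm pays their minimum. The states $s_1,\ldots,s_h$ appear in this order on the walker's route. By the triangle inequality, the algorithm's transition cost exceeds the walker's by at most $c_{\max}$, which pays for moving from $s_0$ to the walker's starting node. In total, the algorithm pays at most
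\[
(n+4\kappa)(\OPT+2c_{\max})+4\kappa M+c_{\max}\,.
\]
This proves the first statement. The other two follow by taking the plans of Theorem~\ref{thm:plan} and Corollary~\ref{cor:sparse}, respectively.
\end{proof}

\subsection{Lower bounds}\label{sec:lower}

Two elementary arguments show that the linear bound cannot be improved. The first uses the standard adversary from \cite{BLS}. For randomized algorithms, competitiveness refers to the expected cost on a task sequence fixed in advance.

\begin{lemma}\label{lem:lower}
Every task system with $n\ge2$ states has $\rho(N,c)\ge n$. For every $n\ge4$, there is a task system with $n$ states in which no randomized algorithm has competitive ratio below $\lfloor n/2\rfloor/2$.
\end{lemma}
\begin{proof}
Let $\varepsilon=\min_{e\in A}c(e)$. Given a deterministic algorithm, issue $h$ tasks, each with cost $\varepsilon$ in the algorithm's current state and $0$ elsewhere. The algorithm pays at least $\varepsilon h$. Some state is charged at most $h/n$ times, so $\OPT\le c_{\max}+\varepsilon h/n$. Letting $h\to\infty$ proves the first statement.

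For the second, let $k=\lfloor n/2\rfloor$. Divide the states into $k$ cyclically ordered layers with at least two states each. Join every state to every state of the next layer by an arc of cost $1$, and let $c$ be the shortest path distance. Distinct states in the same layer are at distance $k$.

The tasks come in rounds that follow the layers cyclically, beginning with the layer after that of $s_0$. The first task of a round costs $0$ on the current layer and $k$ elsewhere. The second costs $0$ on one uniformly random state of that layer and $k$ elsewhere. In hindsight, each round can be served at cost $1$. An online algorithm that processes the first task outside the layer pays $k$. Otherwise, with probability at least $1/2$ it is in the wrong state when the second task arrives, and must then pay at least $k$. Its expected cost is thus at least $k/2$ per round. For any number of rounds, the same bound therefore holds for some fixed task sequence.
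\end{proof}

\section{Conclusions}\label{sec:conclusions}

The deterministic competitive ratio of every task system with $n$ states is $\Theta(n)$, so dropping the symmetry assumption changes it by at most a constant factor. Balancing the reduced costs makes the required frequencies of moves into a circulation. Landmarks that work for all potentials bring the cost of this circulation down to $O(n)$.

We have not determined the best constant. The proof gives roughly $2\cdot10^{10}$, and we know of no task system whose ratio exceeds the symmetric value $2n-1$. It would be interesting to decide whether $\rho(N,c)\le2n-1$ always holds.

We also make no claim about running time. The plan depends only on $(N,c)$, but its construction uses exact solutions of concave programs, and the period of the timetable can be long when the costs vary widely. The recursion tolerates constant-factor losses, which suggests looking for a fast approximate version of Lemma~\ref{lem:balance}, as Orlin and V\'egh \cite{OV} found for min-balancing.

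\end{document}
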